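\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\hull}{hull}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{maincorollary}[maintheorem]{Main Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem*{remarks}{Remarks}

\title{Ending laminations for convex projective surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

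\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be the fundamental group of a closed oriented hyperbolic surface. We study how convex cocompact representations $\Gamma\to\SL(4,\R)$ degenerate. We prove that every representation on the boundary of the convex cocompact locus fails to be projective Anosov along a \emph{geodesic lamination}. We then let $\Gamma$ act discretely and faithfully on an arbitrary properly convex domain in $\RP^3$, with cyclic face stabilizers. We show that two laminations, one for each end of the quotient, carry every ergodic geodesic current whose top two Lyapunov exponents agree. Results of this kind were known for Kleinian groups, by Thurston and Bonahon, and for coaffine representations, by Bobb and Farre.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A surface group acting convex cocompactly on $\RP^3$ is the projective counterpart of a quasi-Fuchsian group. In genus $g$ these actions form an open set of dimension $30g-30$ in the $\SL(4,\R)$-character variety, which contains the quasi-Fuchsian groups of both hyperbolic and anti-de Sitter geometry. In this article, we ask what happens on its boundary.

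Two slices of this boundary are understood. For Kleinian groups, Thurston \cite{Thurston} and Bonahon \cite{Bonahon} showed that degeneration is recorded by \emph{ending laminations}. For coaffine representations, which fix a point of $\RP^3$, Bobb and Farre \cite{BF26} recently found that the Anosov property also fails along a lamination, namely the stretch locus of a best Lipschitz function.

The two mechanisms have little in common. In the first, curves become short and the group is distorted. In the second, the group stays quasi-isometrically embedded, and its top eigenvalue collides with a character. A Zariski dense representation comes with neither a negatively curved manifold nor a character. We show that laminations govern its degeneration nonetheless:
\begin{itemize}
\item \emph{Existence}: at every boundary point, the Anosov property fails along a lamination.
\item \emph{One lamination for each end}: in the absence of affine and coaffine subgroups, two laminations carry all ergodic currents with no gap.
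\end{itemize}

\subsection{The boundary of the convex cocompact locus}

Throughout, $S$ is a closed oriented hyperbolic surface of genus $g$, $\Gamma=\pi_1S$, and $V=\R^4$. Following \cite{DGK}, a representation $\rho:\Gamma\to\SL(V)$ is \textbf{convex cocompact} if it is projective Anosov and preserves a properly convex domain in $\PP(V)$.

The Anosov condition asks for a dominated splitting of the flat bundle of $\rho$ over the geodesic flow of $S$. We say that $\rho$ is \textbf{Anosov along} a closed set of geodesics if such a splitting exists over that set (Definition \ref{def:along}).

\begin{maintheorem}[Existence of ending laminations]\label{main:existence}
Let $\rho:\Gamma\to\SL(4,\R)$ be a limit of convex cocompact representations. If $\rho$ is not convex cocompact, then there is a geodesic lamination of $S$ along which $\rho$ is not Anosov.
\end{maintheorem}

Nothing is assumed about the Zariski closure of $\rho$, its distortion, or its limit set. Since convex cocompactness is an open condition, simple geodesics suffice to locate the whole boundary.

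\begin{maincorollary}
The convex cocompact representations form a union of connected components of the set of representations $\Gamma\to\SL(4,\R)$ that are Anosov along all complete simple geodesics.
\end{maincorollary}

\subsection{Two ends and two laminations}

The second theorem applies to discrete groups, whether or not they are limits. Let $m$ be an ergodic probability measure for the geodesic flow on $T^1S$, that is, an ergodic oriented geodesic current. For an $m$-typical geodesic $\ell$ of $\HH$, choose $\gamma_t\in\Gamma$ taking $\ell(0)$ to within bounded distance of $\ell(t)$. The \textbf{Lyapunov exponents} of $m$ are
\[\chi_i(m)=\lim_{t\to\infty}\tfrac1t\log\sigma_i(\rho(\gamma_t)),\]
where $\sigma_1\ge\dots\ge\sigma_4$ are the singular values. Call $m$ \textbf{degenerate} if $\chi_1(m)=\chi_2(m)$. For a Kleinian group, this says that $m$ has length zero. For a closed geodesic $\gamma$, it says that $\rho(\gamma)$ is not proximal.

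\begin{maintheorem}[Two laminations]\label{main:two}
Let $\rho:\Gamma\to\SL(4,\R)$ be discrete and faithful and preserve a properly convex domain $\Omega\subset\RP^3$. Suppose that the stabilizer of every face in $\partial\Omega$ is trivial or cyclic. Then there are geodesic laminations $\lambda^+,\lambda^-\subset S$, possibly empty, such that every degenerate ergodic measure is carried by $\lambda^+$ or by $\lambda^-$.
\end{maintheorem}

\begin{maincorollary}\label{main:closed}
Under the same hypotheses, every $\gamma\ne1$ for which $\rho(\gamma)$ is not proximal is a power of a simple closed curve. These curves form two multicurves, so there are at most $6g-6$ of them.
\end{maincorollary}

\begin{remarks}\leavevmode
\begin{enumerate}
\item The domain need not be strictly convex, $C^1$, or Gromov hyperbolic.
\item The stabilizer of a face virtually fixes a point or a plane. So the hypothesis only excludes non-abelian coaffine and affine subgroups. It holds for Kleinian groups, and whenever all non-abelian subgroups act irreducibly.
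\item The hypothesis cannot be dropped. Take the sum of a Hitchin representation into $\SL(3,\R)$ and a positive character, rescaled to have determinant one. It preserves a cone over a disk. By choosing the character, any given homologically non-trivial curve can be made non-proximal.
\end{enumerate}
\end{remarks}

\subsection{Context and relation to other works}

\paragraph{Kleinian groups.}
For representations into $\mathrm{SO}_\circ(3,1)$, both theorems follow from \cite{Thurston,Bonahon}. We borrow pleated surfaces from Thurston, and from Bonahon the idea of comparing intersection on $S$ with linking in an end. Their arguments rest on area estimates in negative curvature. These fail in Hilbert geometry, which may contain flats, and our proofs use no area estimate. We do not prove topological tameness, nor a classification by end invariants.

\paragraph{Coaffine representations.}
The closest earlier work, and our starting point, is \cite{BF26}. It treats coaffine deformations of convex divisible groups in every dimension and describes their limit sets in detail. We work only with surface groups, but with all representations. Bending laminations of coaffine convex cores are studied in \cite{BF24}. The cut-and-paste argument of \S\ref{sec:planar} is a form of the standard fact that the stable norm of a surface is computed by simple curves.

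\paragraph{Simple Anosov representations.}
The Anosov condition over a closed subflow was studied by Wang \cite{Wang}. Tholozan and Wang \cite{TW} showed that in higher dimensions the Anosov property is not detected by simple closed curves. Minsky and Wang \cite{MW} develop ending currents for actions on Gromov hyperbolic spaces, and construct a surface group acting on $\mathbb H^4$ whose only cusp is a non-simple curve. In particular, Main Theorem \ref{main:two} is false in $\RP^4$.

\paragraph{Closedness.}
Benoist \cite{BenoistIII} proved that holonomies of strictly convex structures on a closed manifold form a closed set. Main Theorem \ref{main:existence} is a counterpart for $S\times[0,1]$, where the boundary is the only obstruction.

\subsection{Outline}
We describe the arguments in \S\ref{sec:about} and collect background in \S\ref{sec:prelim}. Main Theorem \ref{main:existence} is proved in \S\S\ref{sec:planar}--\ref{sec:cc}. Main Theorem \ref{main:two} is proved in \S\S\ref{sec:accumulate}--\ref{sec:curtains}, independently of the first. Some questions appear in \S\ref{sec:questions}.

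\section{About the proofs}\label{sec:about}

\subsection{Existence}
Suppose that $\rho_n\to\rho$ and that $\rho$ is Anosov along all laminations. The two boundary surfaces of the convex core of $\rho_n$ are pleated along laminations, so they converge to an open subset $T$ of the boundary of a convex body $K$.

Two things could still go wrong. The invariant domains of $\rho_n$ could collapse onto the core, so that $T$ lies at infinity. Or the limit set could grow segments that stick out of $K$. One estimate excludes both: along a straight ray in $T$, the direction normal to $T$ is dominated (Proposition \ref{prop:normal}). For a leaf this is the hypothesis. A ray in a flat face need not be simple, but it can be cut into simple loops.

\subsection{Two laminations}
Embed $\HH$ equivariantly in $\Omega$ as a plane $\Sigma$. We first show that a typical degenerate geodesic accumulates on at most three segments of $\partial\Omega$. It then bounds a proper surface, its \emph{curtain}, which accumulates only there. A parity count assigns the curtain to one side of $\Sigma$. Curtains of crossing geodesics on the same side must meet at infinity, and by recurrence this would give a face a non-cyclic stabilizer.

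\section{Preliminaries}\label{sec:prelim}

\subsection{Convex sets}
Let $\Omega$ be a properly convex domain, covered by an open convex cone $\widehat\Omega$. We often use one symbol for a vector and its projective class. Write $u\le v$ if $v-u$ lies in the closure of $\widehat\Omega$, and set
\[M(u/v)=\inf\{a>0:u\le av\},\qquad d(u,v)=\tfrac12\log\big(M(u/v)M(v/u)\big).\]
The function $d$ is lower semi-continuous on $\overline\Omega\times\overline\Omega$. It is finite exactly on pairs in a common open face, where it is the Hilbert metric of that face. Its balls are convex, and discrete groups act properly on $\Omega$.

When $\Omega\subset\PP(V)$, a point of $\partial\Omega$ is a \textbf{smooth point}, an \textbf{edge point} or a \textbf{vertex} according as its supporting functionals span a space of dimension $1$, $2$ or $3$. There are only countably many vertices and two-dimensional faces.

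After twisting by a character $\Gamma\to\{\pm1\}$, a representation preserving $\Omega$ preserves $\widehat\Omega$. We always assume this.

\subsection{The Anosov property along a set of geodesics}
Given $\rho$, choose a smooth family of Euclidean norms $\|\cdot\|_t$ on $V$, for $t\in\HH$, with $\|\rho(\gamma)v\|_{\gamma t}=\|v\|_t$. By a partition of unity, they can be taken to depend continuously on $\rho$. Dual norms are written in the same way. If $\rho$ preserves $\widehat\Omega$ and $v:\HH\to\widehat\Omega$ is continuous and equivariant, then compactness of $S$ gives, uniformly in $t$,
\begin{equation}\label{eq:monotone}
\|u\|_t\lesssim\|u'\|_t\ \text{ if }0\le u\le u',\qquad \|h\|_t\asymp h(v(t))\ \text{ if }h\ge0\text{ on }\widehat\Omega.
\end{equation}
Also $\|\rho(\gamma)v\|\asymp\|\rho(\gamma)\|$ for $v$ in a compact subset of $\widehat\Omega$.

\begin{definition}\label{def:along}
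Let $\mathcal G\subset T^1S$ be closed and flow invariant. Then $\rho$ is \textbf{Anosov along $\mathcal G$} if the geodesics $\ell$ of $\HH$ lying over $\mathcal G$ carry a continuous, equivariant, flow invariant splitting $V=\R p\oplus\ker f$, and there are $b,c>0$ with
\[\frac{\|p\|_{\ell(t)}}{\|p\|_{\ell(0)}}\le b\,e^{-ct}\,\frac{\|w\|_{\ell(t)}}{\|w\|_{\ell(0)}}\qquad\text{for all }t\ge0\text{ and }0\ne w\in\ker f.\]
For a lamination, we use both orientations of all leaves.
\end{definition}

For $\mathcal G=T^1S$ this is the projective Anosov condition. Then $p=\xi(x)$ and $f=\xi^*(y)$ for the geodesic from $y$ to $x$, where $\xi,\xi^*$ are the boundary maps.

We use the standard properties of dominated splittings (see \cite{BPS,Wang}). The splitting is unique. It persists, continuously and with uniform constants, when $\rho$ is perturbed. It also extends to the orbits that stay in a small neighborhood of $\mathcal G$.

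Let $\mathcal S\subset T^1S$ be the closed set of vectors tangent to complete simple geodesics.

\begin{lemma}\label{lem:uniform}
If $\rho$ is Anosov along every geodesic lamination, then it is Anosov along $\mathcal S$.
\end{lemma}
\begin{proof}
Suppose not. Since the property extends to neighborhoods, Zorn's Lemma gives a minimal closed invariant set $\mathcal G\subset\mathcal S$ along which it fails. By uniqueness of the splitting, $\mathcal G$ is not a union of two proper closed invariant subsets. So every non-empty invariant open subset of $\mathcal G$ is dense, and $\mathcal G$ has a dense orbit. The closure of a simple geodesic is a lamination, which is a contradiction.
\end{proof}

\subsection{Convex cocompactness}
We need the following results from \cite[Theorems 1.15 and 1.17, and \S1.4]{DGK}.

\begin{theorem}\label{thm:DGK}
Let $\rho:\Gamma\to\SL(V)$ be discrete and faithful. Each of the following implies that $\rho$ is convex cocompact.
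\begin{enumerate}
\item It preserves a properly convex domain $\Omega$ and acts cocompactly on a non-empty closed convex subset of $\Omega$ whose closure contains all accumulation points of all orbits in $\Omega$.
\item It is projective Anosov, and the complement of the planes $\ker\xi^*(y)$ has an invariant component.
\end{enumerate}
Convex cocompactness is an open condition and is preserved by duality.
\end{theorem}

Write $|\gamma|$ for the length of the closed geodesic of $\gamma$. By \cite{KP}, $\rho$ is projective Anosov if the moduli of the top two eigenvalues of $\rho(\gamma)$ have ratio at least $e^{c|\gamma|}$, for some $c>0$ and all $\gamma$. A limit of discrete faithful representations of $\Gamma$ is discrete and faithful \cite{GM}.

\subsection{Recurrence}
The following is a form of Atkinson's recurrence theorem \cite{Atkinson}.

\begin{lemma}\label{lem:atkinson}
Consider an ergodic probability preserving map, an integrable function $a$, and a set $E$ of positive measure. Suppose that, almost everywhere on $E$, the Birkhoff sums of $a$ tend to $+\infty$ along the return times to $E$. Then $\int a>0$.
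\end{lemma}

\section{Cutting loops and planar limits}\label{sec:planar}

In \S\S\ref{sec:planar}--\ref{sec:cc} our hypotheses are:
\begin{itemize}
\item the representations $\rho_n$ are convex cocompact and converge to $\rho$;
\item $\rho$ is Anosov along every lamination, and hence along $\mathcal S$.
\end{itemize}
The goal is to prove that $\rho$ is convex cocompact. We pass to subsequences freely.

Let $\Lambda_n=\xi_n(\partial\HH)$. Let $C_n\subset V$ and $C_n^\vee\subset V^*$ be the closed invariant convex cones generated by the images of $\xi_n$ and $\xi_n^*$, with signs chosen so that they pair non-negatively. We may assume that they converge to $\rho$-invariant closed convex cones $C$ and $C^\vee$.

For a simple geodesic from $y$ to $x$, the splitting of $\rho$ is given by $p_x=\lim\xi_n(x)\in C$ and $f_y=\lim\xi_n^*(y)\in C^\vee$. Thus
\begin{equation}\label{eq:transverse}
f_x(p_x)=0,\qquad f_y(p_x)>0\quad\text{whenever the geodesic $yx$ is simple.}
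\end{equation}
If $x_1x_2x_3$ is an ideal triangle with simple sides, then the matrix $\big(f_{x_i}(p_{x_j})\big)$ has positive determinant. In particular, the three vectors $p_{x_j}$ are linearly independent.

\subsection{The cost of a loop}
Let $H$ be a three-dimensional vector space and $\Phi\subset\PP(H)$ a properly convex domain. Let $G<\GL(H)$ preserve $\widehat\Phi$ and act freely and properly on $\Phi$. A polygonal loop in $\Phi/G$ with holonomy $g$ lifts to vectors $u_0,\dots,u_k=gu_0$ of $\widehat\Phi$. Its \textbf{cost} is $\prod_iM(u_{i+1}/u_i)$, which does not depend on the lift. Write $r(g)$ for the spectral radius of $g$ on $H$.

\begin{lemma}[Cutting Lemma]\label{lem:cut}
Given such a loop and $\eta>0$, there are non-trivial $g_1,\dots,g_j\in G$, represented by simple loops in $\Phi/G$, such that $g$ is a product of conjugates of the $g_i$, each used once, and $\prod r(g_i)\le e^\eta\cdot\mathrm{cost}$.
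\end{lemma}
\begin{proof}
Suppose that $u=\alpha e^++\beta e^-$ and $u'=\alpha'e^++\beta'e^-$ lie on a chord of $\Phi$ with endpoints $e^\pm$, with $u'$ nearer to $e^+$. Then $M(u'/u)=\alpha'/\alpha$. So subdividing an edge does not change the cost, and the cost is multiplicative when a loop is cut in two at a self-intersection. Since $gu_0\le\mathrm{cost}\cdot u_0$, every loop costs at least the spectral radius of its holonomy.

Move the loop into general position, changing the cost by a factor of at most $e^\eta$. Cut until all loops are simple, and discard the contractible ones, which cost at least $1$.
\end{proof}

\subsection{Planar limits}
The next case is essentially that of \cite{BF26}. We include a short proof.

\begin{proposition}\label{prop:planar}
If $C$ or $C^\vee$ has empty interior, then $\rho$ is convex cocompact.
\end{proposition}
\begin{proof}
By duality, we may assume that $C$ spans a proper subspace $H$. By the determinant computation above, $\dim H=3$ and $C$ contains no line. Let $\Phi$ be the interior of $\PP(C)$ in $\PP(H)$.

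The map $\Stab(H)\to\PGL(H)$ has solvable kernel. By Auslander's theorem \cite[Theorem 8.24]{Rag}, the closure of the image of the discrete group $\rho(\Gamma)$ has solvable identity component. As $\Gamma$ has no non-trivial solvable normal subgroup, it acts faithfully and discretely on $\Phi$. So $\Phi/\Gamma\cong S$. By \cite{BenoistI}, $\Phi$ is strictly convex and $\rho|_H$ is projective Anosov.

Let $\kappa(\gamma)$ be the modulus of the eigenvalue of $\rho(\gamma)$ on $V/H$, and set
\[a(\gamma)=\log r(\rho(\gamma)|_H)+\tfrac13\log\kappa(\gamma),\qquad\varphi(\gamma)=\tfrac43\log\kappa(\gamma).\]
Then $\varphi$ is a homomorphism. Also $a(\gamma)\asymp|\gamma|$, since $e^{a(\gamma)}$ is the top eigenvalue of the unimodular part of $\rho(\gamma)|_H$. A simple closed curve $\gamma$ has its attracting line in $H$ and an eigenvalue gap proportional to $|\gamma|$. So there is $0<\epsilon<1$ such that $\varphi\le(1-\epsilon)a$ on simple closed curves.

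For any $\gamma\neq1$, the axis in $\Phi$ projects to a loop of cost $r(\rho(\gamma)|_H)$. Lemma \ref{lem:cut} gives simple curves $\gamma_i$ with $\sum\varphi(\gamma_i)=\varphi(\gamma)$ and $\sum a(\gamma_i)\le a(\gamma)+\eta$. Hence $\varphi\le(1-\epsilon)a$ on all of $\Gamma$. Together with the gap for $\rho|_H$, this gives a uniform eigenvalue gap, so $\rho$ is projective Anosov.

Each $\xi^*(y)$ is non-negative on $C$ and non-zero on $H$, so its kernel misses $\Phi$. Theorem \ref{thm:DGK}(2) completes the proof.
\end{proof}

From now on, $C$ and $C^\vee$ have non-empty interior. Then $K=\PP(C)$ is a compact convex body in an affine chart, and $K_n=\PP(C_n)$ converges to it. Fix a vector $o$ in the interior of $C$. The set
\[\Omega=\PP\{v: f(v)>0\text{ for all }f\in C^\vee\setminus\{0\}\}\]
is a $\rho$-invariant properly convex domain containing the interior of $K$.

\section{Convergence of the boundary of the convex core}\label{sec:pleated}

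The first lemma is the usual description of the boundary of a convex hull; compare \cite{Thurston,BF24}.

\begin{lemma}\label{lem:pleating}
For large $n$, the set $\partial K_n\setminus\Lambda_n$ consists of two $\Gamma$-invariant disks $D_n^\pm$. There are maximal laminations $\mu_n^\pm$ of $S$ such that the open segments and triangles spanned by the $\xi_n$-images of the ideal vertices of the lifted leaves and triangles of $\mu_n^\pm$ lie in $D_n^\pm$ and are pairwise disjoint.
\end{lemma}
\begin{proof}
The plane $\ker\xi_n^*(x)$ meets $K_n$ only in $\xi_n(x)$, so $\Lambda_n$ is exactly the set of extreme points. This Jordan curve cuts the sphere $\partial K_n$ into two disks, each a union of open faces of dimension $1$ and $2$. Each disk is invariant, because $\Gamma$ preserves the orientations of the sphere and the curve.

The one-dimensional faces in a disk are disjoint arcs with endpoints on $\Lambda_n$. A segment that is a limit of such faces cannot enter a two-dimensional face, so it is again such a face. The geodesics with the same endpoints therefore form an invariant lamination.

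A complementary region $G$ of this lamination corresponds to a Jordan domain in the disk with no one-dimensional face. That domain is a single planar face, whose extreme points are the images of the ideal points of $G$, in the same cyclic order. So any maximal completion of the lamination will do.
\end{proof}

We may assume that $\mu_n^\pm$ converges in the Hausdorff topology to a maximal lamination $\mu^\pm$. Let $X=\HH\times\{+,-\}$, with these laminations drawn on the two sheets.

\begin{lemma}\label{lem:maps}
There are continuous equivariant maps $P_n:X\to\partial C_n\setminus\{0\}$ converging locally uniformly to a map $P:X\to\partial C\setminus\{0\}$. After projectivizing, $P_n$ is an injection into $\partial K_n\setminus\Lambda_n$, and $P$ takes each leaf or triangle of $\mu^\pm$ homeomorphically to the open segment or triangle spanned by the corresponding vectors $p_x$.
\end{lemma}
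\begin{proof}
We define $P$; the same formulas define $P_n$. Let $\ell$ be a leaf from $y$ to $x$, and fix a large $L$. Let $v^+(t)$ and $v^-(t)$ be the positive multiples of $p_x$ and $p_y$ with
\[\int_{-L}^L\log\|v^\pm(t)\|_{\ell(t+s)}\,ds=0,\]
and put $P(\ell(t))=v^+(t)+v^-(t)$. This does not depend on the orientation of $\ell$. Let $u(t)=\log(\|p_y\|_{\ell(t)}/\|p_x\|_{\ell(t)})$. The logarithm of the ratio of the two coefficients has derivative $\frac1{2L}(u(t+L)-u(t-L))$. Since $p_y\in\ker f_y$, this is uniformly positive once $L$ is large, also for $\rho_n$. So $\ell$ is mapped homeomorphically onto its segment.

Three pairwise tangent horocyclic arcs cut an ideal triangle into three spikes and a central region. In a spike, extend $P$ affinely in arc length along each horocyclic arc. The image segments sweep out a corner of the projective triangle, because their endpoints move monotonically along its sides. Identify the central region with the standard simplex by a fixed symmetric homeomorphism that is affine on each arc, and extend linearly. This maps the ideal triangle homeomorphically to the projective one.

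Suppose $t_n\to t$ in $X$. If the $t_n$ lie on leaves, then $P_n(t_n)\to P(t)$ by continuity of the splitting over $\mathcal S$. If they lie in triangles whose centers stay bounded, these triangles subconverge to a triangle of $\mu^\pm$, and the formula passes to the limit. Otherwise $t_n$ lies on a horocyclic arc that shrinks to $t$, and $P_n(t_n)$ is a convex combination of two vectors tending to $P(t)$. The same argument shows that each map is continuous. Injectivity of $P_n$ is Lemma \ref{lem:pleating}.
\end{proof}

\begin{lemma}\label{lem:open}
The map $P$ induces a homeomorphism from $X$ onto an open subset $T$ of $\partial K$. If $b_n\in\partial K_n$ converges to $P(t)$, then $b_n=P_n(t_n)$ for large $n$, with $t_n\to t$. In particular, no point of $T$ is a limit of points of $\Lambda_n$.
\end{lemma}
\begin{proof}
Identify all the spheres $\partial K_n$ and $\partial K$ by radial projection from $o$. Say that a closed disk $R\subset X$ around $t$ \emph{isolates} $t$ if $P(t)\notin P(\partial R)$. In that case, a small connected neighborhood $U$ of $P(t)$ misses $P_n(\partial R)$ and meets $P_n(R)$ for all large $n$. By invariance of domain, $U\subset P_n(R)$. As $P_n$ is injective, it follows that $P(t')\ne P(t)$ for $t'\notin R$. So it suffices to isolate each $t$ by arbitrarily small disks; invariance of domain then shows that $P$ is open.

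If $t$ lies in an open triangle, any small disk isolates it. Hence the image of a leaf never meets the image of an open triangle.

If $t$ lies on a leaf, choose nearby points $t_\pm$ of that leaf, on either side of $t$. The triangles are dense, so on each side of the leaf there are arcs inside open triangles that run arbitrarily close to $[t_-,t_+]$. Two such arcs, joined by short transversals through $t_\pm$, bound a disk. It isolates $t$, since $P(t_\pm)\ne P(t)$.
\end{proof}

\begin{lemma}\label{lem:faces}
Every open face of $K$ that meets $T$ is contained in $T$.
\end{lemma}
\begin{proof}
The Hilbert metrics of all faces are bounded below by one multiple of the Euclidean metric of the chart. Since $T$ is open and $T/\Gamma$ is compact, there is $\delta>0$ such that $T$ contains the $\delta$-ball around each of its points in the open face of that point. Open faces are connected.
\end{proof}

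\section{Domination along rays in the boundary}\label{sec:normal}

For $w=P(t)\in T$, write $\|\cdot\|_w=\|\cdot\|_t$. This section proves the main estimate.

\begin{proposition}\label{prop:normal}
Let $w_0\in T$ and $e\in\partial K\setminus T$, and let $h$ be a supporting functional of $K$ that vanishes on both. Then $[w_0,e)\subset T$, and there are points $w_k$ of this ray with
\[\|e\|_{w_k}\|h\|_{w_k}\to0\qquad\text{and}\qquad\|w_0\|_{w_k}\|h\|_{w_k}\to\infty.\]
\end{proposition}

We begin with simple curves in a flat face. Let $\Phi\subset T$ be a two-dimensional open face, with span $H$ and stabilizer $\Gamma_\Phi$. Then $\Phi/\Gamma_\Phi$ is an open subset of one of the two copies of $S$ in $T/\Gamma$. For $\gamma\in\Gamma_\Phi$, let $\kappa(\gamma)>0$ be the eigenvalue on $V/H$ and $r(\gamma)$ the spectral radius on $H$.

\begin{lemma}\label{lem:type}
There is $\epsilon>0$ such that $r(\gamma)\ge e^\epsilon\kappa(\gamma)$ whenever $\gamma\in\Gamma_\Phi$ represents an essential simple closed curve.
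\end{lemma}
\begin{proof}
Simple closed curves have a uniform eigenvalue gap, so we need only show that $p_{\gamma^+}\in H$. Suppose not. Then $H$ is the repelling plane $\ker f_{\gamma^-}$, and in particular $p_{\gamma^-}\in H$.

The set $G=P^{-1}(\Phi)$ is a connected open union of leaves and triangles. So it is convex and bounded by leaves, and its translates are disjoint or equal. If $x$ is an endpoint of a boundary leaf, then $p_x\in H$. The axis $A$ of $\gamma$ lies in $\overline G$ and is not a boundary leaf, so $A\subset G$.

Consider a component of $G\setminus\Gamma A$ adjacent to $A$. It is a complementary region of a geodesic lamination, so it covers a finite area surface with geodesic boundary, whose interior embeds in $S$. Choose an ideal triangulation of this surface in which every end of an edge goes out a spike or spirals to a closed boundary curve. We may prescribe the directions of spiraling, and at each copy of $\gamma$ we spiral toward $\gamma^-$.

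Some edge lifts to a simple geodesic from $\gamma^-$ to a point $x$. Here $x$ is an endpoint of a boundary leaf of $G$ or a $\Gamma_\Phi$-translate of $\gamma^-$. In either case $p_x\in H=\ker f_{\gamma^-}$, contradicting \eqref{eq:transverse}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:normal}]
The open segment $(w_0,e)$ lies in one open face of $\partial K$, which meets $T$ near $w_0$. So the first claim follows from Lemma \ref{lem:faces}.

Let $\mathcal R$ be the space of projective quadruples $(e^-,w,e^+,h)$, where $e^-\in K$, $e^+\in\partial K\setminus T$, $w\in T\cap[e^-,e^+]$, and $h$ supports $K$ along this segment. Then $\mathcal R/\Gamma$ is compact. Define a continuous equivariant map $\tau:\mathcal R\to\mathcal R$ that replaces $w$ by the sum of the $\|\cdot\|_w$-unit vectors of $C$ representing $w$ and $e^+$. Under iteration, $w$ converges to $e^+$.

The increments under $\tau$ of
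\begin{equation}\label{eq:two}
-\log\big(\|e^+\|_w\|h\|_w\big)\qquad\text{and}\qquad\log\big(\|e^-\|_w\|h\|_w\big)
\end{equation}
are continuous functions on $\mathcal R/\Gamma$. We show that both have positive integral for every ergodic $\tau$-invariant probability measure. Their Birkhoff sums then tend to $+\infty$ at every point, and the point $(w_0,w_0,e,h)$ gives the Proposition.

Fix such a measure. Almost surely $e^-\notin T$. Otherwise the distance in $X$ from $e^-$ to $w$ would be finite and tend to infinity under iteration, contradicting Poincar\'e recurrence. By Lemma \ref{lem:atkinson}, it is enough to show that both quantities in \eqref{eq:two} tend to $+\infty$ along the returns to some set of positive measure.
\medskip

\noindent\textbf{1) Leaves.} Suppose that almost every line $(e^-,e^+)$ is the image of a leaf from $y$ to $x$. Then $h(p_x)=0$, so $\|h\|_w$ is comparable to the norm of its restriction to $\ker f_y$. By Definition \ref{def:along}, $\|p_x\|_w\|h\|_w$ decays exponentially toward $x$. Applying this to the reversed leaf shows that $\|p_y\|_w\|h\|_w$ grows exponentially toward $x$.
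\medskip

\noindent\textbf{2) Flat faces.} A line that is not a leaf enters a triangle or crosses a leaf, so it is a chord of a two-dimensional open face. There are countably many such faces. So we can find one, $\Phi\subset T$, containing arbitrarily small convex open sets $U$, around a fixed point, for which the event $w\in\Gamma U$ has positive measure. Take $U$ so small that it is disjoint from its translates and that $\tau$ moves each of its points out of it.

Consider consecutive returns $w\in U$ and $w'\in\rho(\gamma)U$. Then $\gamma\in\Gamma_\Phi$, and $\gamma\ne1$ by convexity of $U$. Represent each point by a vector of unit length in its own norm, and write
\[w=\alpha e^++\beta e^-,\qquad w'=\alpha'e^++\beta'e^-.\]
Put $\eta=\epsilon/6$. For $U$ small, the loop $w,w',\rho(\gamma)w$ costs at most $e^\eta\alpha'/\alpha$. Also $\|h\|_{w'}\le e^\eta\kappa(\gamma)\|h\|_w$, since $\ker h=H$. Lemmas \ref{lem:cut} and \ref{lem:type} give $\alpha'/\alpha\ge e^{\epsilon-2\eta}\kappa(\gamma)$, because at least one simple loop occurs and $\kappa$ is a character.

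So each return multiplies $\alpha/\|h\|_w$ by at least $e^{\epsilon/2}$. Reversing the line, each return divides $\beta/\|h\|_w$ by at least $e^{\epsilon/2}$. Finally, $\alpha\|e^+\|_w\asymp1\asymp\beta\|e^-\|_w$ by compactness, since $e^\pm\notin T$. Thus both quantities in \eqref{eq:two} tend to $+\infty$ along the returns.
\end{proof}

\section{The limit is convex cocompact}\label{sec:cc}

\subsection{The boundary of the core does not go to infinity}

\begin{proposition}\label{prop:inside}
We have $T\subset\Omega$.
\end{proposition}
\begin{proof}
Let $B\subset X$ be a compact set such that the translates of its interior cover $X$. Set
\[\theta_n=\min\left\{\frac{f(P_n(t))}{f(o)}:t\in B,\ f\in\xi_n^*(\partial\HH)\right\}>0.\]
It suffices to bound $\theta_n$ away from zero. For then every non-zero $f\in C^\vee$ is positive on $P(B)$.

Suppose that $\theta_n\to0$. Let the minimum be attained at $t_n$ and $f_n=\xi_n^*(z_n)$, with $f_n(o)=1$, and let $e_n\in C_n$ be a unit vector in $\xi_n(z_n)$. Pass to limits $P_n(t_n)\to w_0$, $f_n\to h$ and $e_n\to e$. Then $h$ supports $K$ at $w_0$ and at $e$, and $e\notin T$ by Lemma \ref{lem:open}. So Proposition \ref{prop:normal} applies.

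Fix a point $w=w_0+ae$ of the ray. Write $w=cP(s)$, with $s$ in the interior of $\gamma B$. The vector $m_n=P_n(t_n)+ae_n$ lies in $C_n$, so $m_n=b_n+\varepsilon_no$ with $b_n\in\partial C_n$ and $\varepsilon_n\ge0$. Here $b_n\to w$. By Lemma \ref{lem:open}, $b_n=c_nP_n(s_n)$ with $s_n\to s$ and $c_n\to c$. Since $f_n\circ\rho_n(\gamma)$ is again a limit functional, for large $n$ we have
\[\theta_n=f_n(m_n)\ge c_nf_n(P_n(s_n))\ge c_n\,\theta_n\,f_n(\rho_n(\gamma)o).\]
Cancel $\theta_n$ and let $n\to\infty$ to get $c\,h(\rho(\gamma)o)\le1$.

By \eqref{eq:monotone}, $h(\rho(\gamma)o)\asymp\|h\|_w$ and $c\asymp\|w\|_w\gtrsim\|w_0\|_w$, with constants independent of $a$. So $\|w_0\|_w\|h\|_w$ is bounded along the ray, contradicting Proposition \ref{prop:normal}.
\end{proof}

Let $\mathcal C=K\cap\Omega$. The quotient $N=\mathcal C/\Gamma$ is an aspherical $3$-manifold with boundary. The two components of $T/\Gamma$ are boundary components of $N$, and each includes as a homotopy equivalence. So their sum vanishes in $H_2(N;\Z/2)$ and is the boundary of a non-zero class in $H_3(N,\partial N;\Z/2)$. It follows that
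\begin{equation}\label{eq:compact}
\mathcal C/\Gamma\text{ is compact}\qquad\text{and}\qquad\partial K\cap\Omega=T.
\end{equation}

\subsection{The core contains every orbital limit point}

\begin{proposition}\label{prop:orbital}
Every accumulation point of an orbit in $\Omega$ lies in $K$.
\end{proposition}
\begin{proof}
Suppose that $z\notin K$ is such a point. The corresponding translates of $o$ subconverge to a point of $K$ at finite distance from $z$. By lower semi-continuity, $\delta=d(z,K)\in(0,\infty)$ is attained at some $p\in K\cap\partial\Omega$. Scale the vectors so that $e^{-\delta}p\le z\le e^\delta p$ in the order of $\widehat\Omega$. Then
\[d(o+ap,\,o+az)\le\delta\quad\text{for all }a>0,\qquad\liminf_{a\to\infty}d(o+az,\,\mathcal C)\ge\delta.\]

By \eqref{eq:compact}, we can translate and rescale so that $o+ap$ stays in a compact set. Along a sequence $a\to\infty$, the images of $o$, $ap$ and $az$ converge to vectors $e^-$, $e^+$ and $z^+$. The vectors $e^\pm$ lie in $C$ and on the boundary of $\widehat\Omega$. Their sum $w=e^-+e^+$ lies in $\mathcal C$, so both are non-zero. We have $0\le z^+\le e^\delta e^+$, and the point $w'=e^-+z^+$ satisfies
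\[d(w',w)=d(w',\mathcal C)=\delta.\]

Separate $\mathcal C$ from the open ball of radius $\delta$ around $w'$. This gives a supporting functional $h$ of $K$ with $h(w)=0$ and $h(w')<0$. So $w\in T$, $h(e^\pm)=0$ and $h(z^+)\ne0$. Also $e^+\notin T$. Apply Proposition \ref{prop:normal} to the ray $[w,e^+)$. By \eqref{eq:monotone},
\[|h(z^+)|\le\|h\|_{w_k}\|z^+\|_{w_k}\lesssim\|h\|_{w_k}\|e^+\|_{w_k}\to0,\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main:existence}]
Suppose that $\rho$ is Anosov along every lamination. If $C$ or $C^\vee$ has empty interior, apply Proposition \ref{prop:planar}. Otherwise, \eqref{eq:compact} and Proposition \ref{prop:orbital} verify Theorem \ref{thm:DGK}(1). In both cases $\rho$ is convex cocompact.
\end{proof}

\section{Where degenerate geodesics accumulate}\label{sec:accumulate}

In this section and the next, $\rho$ and $\Omega$ are as in Main Theorem \ref{main:two}, and $m$ is a degenerate ergodic measure. We call $m$ \emph{periodic} if it is carried by a closed geodesic.

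The manifold $\Omega/\Gamma$ is orientable and irreducible. By \cite{Scott} and \cite[Theorem 10.6]{Hempel}, it has a compact core homeomorphic to $S\times[0,1]$. So there is a smooth equivariant map $F:\HH\to\widehat\Omega$ whose projectivization is a proper embedding. Its image $\Sigma$ divides $\Omega$ into two closed $\Gamma$-invariant halves $\Omega^\pm$. The map $F$ is Lipschitz, and $d(F(z),F(z'))\to\infty$ uniformly as $d_{\HH}(z,z')\to\infty$.

For a geodesic $\ell$, put $v_t=F(\ell(t))$ and $\|\cdot\|_t=\|\cdot\|_{\ell(t)}$. Let $\omega^\pm\subset\partial\Omega$ be the accumulation set of $v_t$ as $t\to\pm\infty$, and let $\omega=\omega^+\cup\omega^-$.

\subsection{Decorated geodesics}
A \textbf{decorated geodesic} is a pair $(\ell,q)$ with $q\in\partial\Omega$. Modulo $\Gamma$, these form a compact space $Y$, with a flow that shifts the parameter of $\ell$. An object attached to $(\ell,q)$ is \emph{invariant} if it is measurable, equivariant, and unchanged by the flow.

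Given an invariant family of non-empty compact sets $Q(\ell)\subset\partial\Omega$, the measure $m$ lifts to an ergodic probability measure $\nu$ on $Y$ with $q\in Q(\ell)$ almost surely. This is the Krylov--Bogolyubov theorem for skew products \cite[\S1.6]{Arnold}. Probabilities refer to $\nu$, and ``almost every decorated geodesic'' refers to its $\Gamma$-invariant lift.

The next lemma is the only place where the hypothesis on face stabilizers is used.

\begin{lemma}\label{lem:atoms}
Let $Z(\ell,q)$ be an invariant set of boundedly many open faces in $\partial\Omega$, and fix a face $\Phi$. For almost every $(\ell,q)$ with $\Phi\in Z(\ell,q)$, the geodesic $\ell$ is the axis of $\Stab(\Phi)$. In particular, if $m$ is not periodic, then almost surely $Z$ contains no vertex and no two-dimensional face.
\end{lemma}
\begin{proof}
Take the set of decorated geodesics with $\Phi\in Z$, modulo $\Stab(\Phi)$. It maps boundedly-to-one to $Y$, so it has finite invariant measure. Hence almost every such $\ell$ is recurrent in $\HH/\Stab(\Phi)$. This is a plane or an annulus, where only the core geodesic is recurrent. The last statement follows by countability.
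\end{proof}

\begin{proposition}\label{prop:accumulate}
The lift $\nu$ can be chosen so that one of the following holds almost surely.
\begin{enumerate}
\item[(I)] The set $A=\bigcup_{z\in\omega}[q,z]$ lies in $\partial\Omega$.
\item[(II)] There is an invariant open triangle $\Theta\subset\Omega$ with $\omega\subset\partial\Theta\subset\partial\Omega$, and each side of $\Theta$ lies in a unique supporting plane. We set $A=\partial\Theta$.
\end{enumerate}
In both cases, $A$ meets boundedly many open faces.
\end{proposition}

The proof occupies the rest of the section.

\subsection{Positive exponent}
Assume that $\chi_1=\chi_2>0$, and put $g_t=\rho(\gamma_t)$. Let $E^+$ and $E^-$ be the Oseledets spaces of $\chi_1$ and $\chi_4$. Thus $E^+$ consists of the vectors whose norm $\|\cdot\|_t$ decays fastest as $t\to+\infty$, and $k=\dim E^+\ge2$.

Since $\|v_t\|_t\asymp1$ and $\|v_t\|_0\asymp\sigma_1(g_t)$, Oseledets' Theorem gives $\omega^\pm\subset\PP(E^\pm)$. Let $\Psi^\pm$ be the smallest closed face of $\overline\Omega$ containing $\omega^\pm$. Each vector over $\Psi^\pm$ is bounded above by a vector over $\hull(\omega^\pm)$. So $\Psi^\pm\subset\PP(E^\pm)$ by \eqref{eq:monotone}, and $\Psi^\pm\subset\partial\Omega$.

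As $\dim\Psi^+\le2$, its extreme points form a compact set. Choose $\nu$ so that $q$ is one of them. To prove (I), we show that $\hull(q,\Psi^-)\subset\partial\Omega$.

Suppose not. Then for some $R$, the event $E$ that this hull meets the ball $B(v_0,R)$ has positive probability. At a return time $t$ to $E$, there are vectors $q'_t$ over $q$ and $w_t$ over $\Psi^-$ such that $g_t^{-1}(q'_t+w_t)$ lies in a fixed compact subset of $\widehat\Omega$. In particular $\|q'_t\|_t$ and $\|w_t\|_t$ are bounded. As $t\to+\infty$ we have $\|w_t\|_0\to0$, because $\chi_4<0$. Therefore
\[\|q'_t\|_0\asymp\sigma_1(g_t)\qquad\text{and}\qquad q'_t+w_t\to q\ \text{ in }\PP(V).\]
So any limit of $g_t/\|g_t\|$ along the returns preserves the closed cone and sends an interior vector to the extreme ray $q$. Such a map has rank one. Hence $\sigma_2(g_t)/\sigma_1(g_t)\to0$ along the returns.

Let $a(t)=\log(\|q\|_0/\|q\|_t)$, and let $J(t)$ be the logarithm of the ratio of the volume forms of $\|\cdot\|_0$ and $\|\cdot\|_t$ on $E^+$. These are additive cocycles, with means $\chi_1$ and $k\chi_1$. Along the returns,
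\[ka(t)-J(t)\ \ge\ k\log\sigma_1(g_t)-\sum_{i\le k}\log\sigma_i(g_t)-O(1)\ \longrightarrow\ +\infty.\]
This contradicts Lemma \ref{lem:atkinson}, applied to an ergodic time map of the flow.

\subsection{Zero exponent}
Now assume that $\chi_1=0$. Then all exponents vanish, and $d(v_0,v_t)=o(|t|)$.

Suppose first that $m$ is carried by a closed geodesic $\gamma$. By Perron--Frobenius, $\rho(\gamma)$ fixes a non-zero functional $f\ge0$. Then $f(v_t)$ is bounded, so $\omega\subset\ker f$. Taking $q\in\omega$ gives (I).

From now on $m$ is not periodic, and $\nu$ is any ergodic lift. By Lemma \ref{lem:atoms}, $q$ is almost surely smooth or almost surely an edge point. A \textbf{trunk} is a line $(z,q)\subset\Omega$ with $z\in\omega$. Alternative (I) says that there is no trunk.

The argument below adapts the counting of trifurcations by Burton and Keane \cite{BK}. In Gromov hyperbolic spaces, a related bound on limit sets is due to Bowen \cite{Bowen}.

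For an event $E$, let $\mathcal T\subset\Z$ be the set of integer times at which the orbit visits $E$. The flow is aperiodic. So for any $N$, an event of positive probability can be shrunk, keeping positive probability, until the points $v_t$ with $t\in\mathcal T$ are $N$-separated. Below, all \emph{rays} end at $q$.

\begin{claim}\label{clm:earlier}
Suppose that the open balls $B(v_t,R)$, $t\in\mathcal T$, are disjoint. Almost surely, every trunk that meets one of them is a limit of rays that meet another of them earlier.
\end{claim}
\begin{proof}
Let each time $s\in\R$ send its Lebesgue mass to the first ball met by $[v_s,q)$, if there is one. By stationarity, the expected mass received at an integer time is at most $1$. So almost surely every ball receives finite mass.

A trunk is a limit of rays $[v_{s_j},q)$ with $|s_j|\to\infty$. Rays from nearby points stay uniformly close. So the set of times whose rays approximate the trunk to a given accuracy has infinite measure. Some of these times must send their mass to an earlier ball.
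\end{proof}

\noindent\textbf{1) Smooth points.} We show that there is no trunk. Let $f$ support $\Omega$ at $q$, so that $\widehat\Omega+\R q=\{f>0\}$. If $v,v'\in\widehat\Omega$ satisfy $f(v)=f(v')$ and $\eta>0$, then $\eta(v+aq)\pm(v'-v)\in\widehat\Omega$ for large $a$. Hence rays converge to each other, uniformly for starting points in a compact set.

Suppose that with positive probability there are two trunks. Then there are $R$, $\delta<1$, $N\gg R$ and an event $E$ of positive probability on which the following hold.
\begin{itemize}
\item Two trunks meet $B(v_0,R)$, and their parts in $B(v_0,R+2)$ are more than $\delta$ apart.
\item Any two rays starting in $B(v_0,R+1)$ are $\delta/4$-close outside $B(v_0,N/2)$.
\end{itemize}
Shrink $E$ so that the points $v_t$, $t\in\mathcal T$, are $N$-separated. The \emph{parent} of $t\in\mathcal T$ is the first other $t'\in\mathcal T$, if any, for which $[v_t,q)$ meets $B(v_{t'},R+\frac12)$.

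We claim that every $t\in\mathcal T$ has two children. Let $L_1,L_2$ be its trunks. By Claim \ref{clm:earlier}, there is a ray $\varrho_i$ that is $\delta/8$-close to $L_i$ in $B(v_t,R+2)$ and meets $B(v_t,R)$ after meeting another ball. Let $t_i\in\mathcal T$ index the last ball of radius $R+1$ that $\varrho_i$ meets before the one at $t$.

Outside $B(v_{t_i},N/2)$, the ray $[v_{t_i},q)$ is $\delta/4$-close to $\varrho_i$. So it meets $B(v_t,R+\frac12)$. If it met another ball of radius $R+\frac12$ on the way, then $\varrho_i$ would meet the concentric ball of radius $R+1$, in the same order because $N\gg R$. This contradicts the choice of $t_i$. So $t$ is the parent of $t_i$. Finally $t_1\ne t_2$, since in $B(v_t,R+\frac12)$ the ray $[v_{t_i},q)$ is $3\delta/8$-close to $L_i$.

By stationarity, the expected numbers of children and of parents are equal. This is a contradiction, so there is at most one trunk.

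Suppose that there is exactly one, $L$. It is invariant, so for some $R$ the times with $d(v_t,L)\le R$ have positive density. The path $v_t$ spends a bounded time in any ball of radius $R+1$. So during $[0,W]$ it passes near points of $L$ that are at distance $\gtrsim W$ from each other. This contradicts $d(v_0,v_t)=o(|t|)$, and (I) holds.
\medskip

\noindent\textbf{2) Edge points.} Now $\widehat\Omega+\R q=\{f_1>0,\ f_2>0\}$. By Lemma \ref{lem:atoms}, the faces $\Psi_i=\overline\Omega\cap\ker f_i$ have dimension at most one. For $\eta\ge0$, let $\Omega_\eta$ be the set of points $u\in\Omega$ that admit a decomposition
\[u=u_1+u_2,\qquad f_i(u_i)=0,\qquad u_i+\eta u\ge0.\]
This set is closed in $\Omega$, and $\bigcap_{\eta>0}\Omega_\eta=\Omega_0=\Omega\cap\hull(\Psi_1,\Psi_2)$.

For $\eta>0$, every ray eventually stays in $\Omega_\eta$, uniformly for starting points in a compact set. Indeed, write the starting point as $v=v_1+v_2$ with $f_i(v_i)=0$. Both $f_1$ and $f_2$ are positive on $v_i+\eta v$, so $v_i+\eta(v+aq)\ge0$ for large $a$.

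It follows that almost surely all trunks lie in $\Omega_0$. Otherwise there are $\eta$, $R$, $N\gg R$ and an event of positive probability on which some trunk has a point in $B(v_0,R)\setminus\Omega_\eta$, while every ray from $B(v_0,R)$ lies in $\Omega_\eta$ outside $B(v_0,N/2)$. Shrink the event to be $N$-separated. By Claim \ref{clm:earlier}, the point in question is a limit of points of $\Omega_\eta$, which is absurd.

If there is no trunk, then (I) holds. If there is one, then $\Psi_1$ and $\Psi_2$ are segments issuing from $q$, and they span a triangle $\Theta\subset\Omega$. The trunk ends in the interior of the third side, so that side lies in $\partial\Omega$ too. A point of $\omega$ is either the end of a trunk or lies in $\Psi_1\cup\Psi_2$. So $\omega\subset\partial\Theta$. If a side had two supporting planes, its endpoints would be vertices, which Lemma \ref{lem:atoms} excludes. Thus (II) holds.

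\subsection{Counting faces}
If $m$ is not periodic, then in each case above $A$ lies in an invariant set of at most three closed faces. By Lemma \ref{lem:atoms} these are points or segments.

If $m$ is carried by $\gamma$, we are in case (I). By the Jordan decomposition, all limits of $\rho(\gamma)^n/\|\rho(\gamma)^n\|$ as $n\to+\infty$ have the same image $U$. Each maps $\widehat\Omega$ to an open subset of $U$. So $\omega^+$ lies in the relative interior of $\PP(U)\cap\overline\Omega$, and hence in one open face. The same holds for $\omega^-$, so $A$ meets at most five open faces. This completes the proof of Proposition \ref{prop:accumulate}.\qed

\section{Curtains and the two ends}\label{sec:curtains}

\subsection{Curtains}
To almost every decorated geodesic we attach a map $\Delta:\mathcal D\to\Omega$, its \textbf{curtain}.

In case (I), let $q_t\ge0$ be the vector over $q$ with $\|q_t\|_t=1$, and put
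\[\mathcal D=\R\times[0,\infty),\qquad\Delta(t,s)=v_t+(e^s-1)q_t.\]
Both partial derivatives lie between $-c\Delta$ and $c\Delta$ for a uniform $c$, so $\Delta$ is uniformly Lipschitz.

In case (II), let $\pi$ be the linear projection onto the span of $\Theta$ along the intersection of the three supporting planes. It maps $\Omega$ onto $\Theta$, so it does not increase distances. Let $\mathcal D$ be the strip $\R\times[0,1]$, glued to $\Theta$ by $(t,1)\sim\pi(v_t)$. The map $\Delta$ is the identity on $\Theta$ and sends $\{t\}\times[0,1]$ to the segment $[v_t,\pi(v_t)]$. Recall that $\Theta$, with its Hilbert metric, is a normed plane.

In both cases $\Delta$ is proper and accumulates only on $A$. Let $Z(\ell,q)$ be the union of the open faces that meet $A$. By lower semi-continuity of $d$, the $1$-neighborhood of the curtain accumulates only on $Z(\ell,q)$.

\begin{lemma}\label{lem:disjoint}
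Let $m,m'$ be degenerate ergodic measures, possibly equal, with lifts as in Proposition \ref{prop:accumulate}. For almost every pair of decorated geodesics, either $\ell$ and $\ell'$ have the same image, or $Z(\ell,q)\cap Z(\ell',q')=\emptyset$.
\end{lemma}
\begin{proof}
Only countably many faces occur with positive measure. By Fubini's Theorem, almost no pair shares any other face. If one of these countably many faces is shared, then by Lemma \ref{lem:atoms} both geodesics are almost surely the axis of its stabilizer.
\end{proof}

Call a geodesic ray of $\HH$ \textbf{free} if its image under $F$ misses the $1$-neighborhood of the curtain. Take $m'=m$ in Lemma \ref{lem:disjoint} and use minimality of the action of $\Gamma$ on $\partial\HH$. This shows that almost surely \emph{the endpoints of free rays are dense in $\partial\HH$}.

\subsection{How a curtain meets $\Sigma$}
A \textbf{thread} is a path $z:[0,\infty)\to\HH$ together with a proper path $\vartheta:[0,\infty)\to\mathcal D$ such that $d(F(z(u)),\Delta(\vartheta(u)))<1$ for all $u$. The path $z$ is proper and crosses no free ray, so it converges to a point of $\partial\HH$.

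\begin{lemma}\label{lem:threads}
Almost surely, every thread converges to an endpoint of $\ell$.
\end{lemma}
\begin{proof}
Suppose not. By flow invariance, there is an event $E$ of positive probability on which some thread converges to a point whose orthogonal projection to $\ell$ lies in $\ell([0,1])$. Select such a thread measurably, by the Jankov--von Neumann theorem. By Egorov's Theorem, we may shrink $E$ so that the following holds: for each $D$ there is $u_D$ such that, for $u\ge u_D$, the point $z(u)$ projects into $\ell([-1,2])$ and is at distance at least $D$ from $\ell$.

Fix $D$ and a large $W$. Each time $4j\in[-W/2,W/2]$ at which the orbit visits $E$ gives a thread of the same curtain. The expected number of these threads is about $\nu(E)W/4$. We construct a \emph{barrier} in $\mathcal D$, consisting of at most two paths, whose image has length at most $cW$, with $c$ independent of $D$. On average, at least half of the threads will meet it at a parameter $u\ge u_D$.

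In case (I), the barrier consists of the top and the two vertical sides of $[-W,W]\times[0,W]$. The position of $\vartheta(u_D)$ relative to $(4j,0)$ has a distribution independent of $j$. So for large $W$, most threads are inside the rectangle at parameter $u_D$. They are proper, so they leave it later.

In case (II), the barrier consists of the path $\pi(v_t)$ for $|t|\le W$, and a circle in $\Theta$ of radius comparable to $W$ that encloses the $W$-neighborhood of this path. None of our threads stays in the strip forever. If one did, it would cross all segments $[v_t,\pi(v_t)]$ in one direction. By recurrence, these have bounded length along an unbounded sequence of times, so $z$ would keep returning to a bounded neighborhood of $\ell$.

So each thread visits $\Theta$ after parameter $u_D$. It then stays in $\Theta$ forever or leaves through some point $\pi(v_{t'})$. The distance from the visit to $\pi(v_{4j})$, and the difference $t'-4j$, have distributions independent of $j$. So for large $W$, most threads meet the barrier.

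For different $j$, the points $z(u)$ at these meetings are at distance at least $D$ from $\ell$, and their projections are at least $1$ apart. So they are $2D-O(1)$ apart in $\HH$. The corresponding points on the image of the barrier are therefore $\psi(D)$-separated, where $\psi(D)\to\infty$ as $D\to\infty$. There are at most $cW/\psi(D)+2$ such points. Letting $W\to\infty$ gives $\nu(E)/8\le c/\psi(D)$, which is false for large $D$.
\end{proof}

\subsection{Proof of Main Theorem \ref{main:two}}
We use locally finite chains with coefficients in $\Z/2$, and identify $\Sigma$ with $\HH$. The curtain carries a $2$-chain with boundary $\ell$. In case (I), it is the whole half-plane. In case (II), it is the strip together with a chain in the plane $\Theta$ bounded by the proper path $\pi(v_t)$.

Move this chain by less than $1$, fixing its boundary, into general position with respect to $\Sigma$. Let $\Delta^\pm$ be its parts in $\Omega^\pm$. Their boundaries $c^\pm$ are $1$-cycles in $\Sigma$ with $c^++c^-=\ell$. Each is a locally finite sum of circles and proper lines, and each end of a line is a thread. By Lemma \ref{lem:threads}, all these ends converge to endpoints of $\ell$.

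Let $n^\pm$ be the number of lines of $c^\pm$ that join the two distinct endpoints of $\ell$. Choose a proper line $\beta$ in $\HH$ whose ends are free rays on opposite sides of $\ell$. It meets $c^\pm$ in a compact set, so $n^\pm$ is finite and $n^\pm\equiv c^\pm\cdot\beta\pmod 2$. Thus
\[n^++n^-\equiv\ell\cdot\beta\equiv1\pmod2.\]

Call $(\ell,q)$ \emph{upper} if $n^+$ is odd for some choice of chain, and \emph{lower} otherwise. In the second case $n^-$ is odd. The upper decorated geodesics form an invariant analytic set. By ergodicity, almost all of them have the same type, which we call the type of $m$.

Let $m$ and $m'$ be upper, possibly equal. Suppose that a set of pairs $(\ell,\ell')$ of positive measure cross. Choose a typical such pair, and chains with $n^+$ and $n'^+$ odd. By Lemma \ref{lem:disjoint}, $\Delta^+$ and $\Delta'^+$ have compact intersection. In general position, this intersection is a compact $1$-chain in $\Omega^+$ with boundary $c^+\cap c'^+$. Hence
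\[c^+\cdot c'^+\equiv0\pmod 2.\]
On the other hand, the endpoints of $\ell$ and $\ell'$ are linked. A circle or line of $c^+$ has odd intersection with one of $c'^+$ exactly when both are lines joining distinct endpoints. Hence
\[c^+\cdot c'^+\equiv n^+n'^+\equiv1\pmod 2,\]
which is a contradiction.

Crossing is an open condition, so no geodesic in the support of $m$ crosses one in the support of $m'$. The closure of the union of the supports of all upper measures is therefore a geodesic lamination $\lambda^+$. The same argument in $\Omega^-$ gives $\lambda^-$.\qed
\medskip

Main Corollary \ref{main:closed} is the case of periodic measures.

\section{Questions}\label{sec:questions}

Our proof of Main Theorem \ref{main:existence} uses the approximating convex cores.

\begin{question}
Does Main Theorem \ref{main:existence} hold for every discrete faithful representation into $\SL(4,\R)$ that preserves a properly convex domain? Is every such representation a limit of convex cocompact ones?
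\end{question}

Domination can in principle fail along a leaf that carries no measure. So the two Main Theorems might describe different laminations.

\begin{question}
Is there a representation on the boundary of the convex cocompact locus with no degenerate ergodic measure?
\end{question}

The unexceptional representations treated in \cite{BF26} have no Cannon--Thurston map.

\begin{question}
Suppose that $\rho$ is as in Main Theorem \ref{main:two} and that $\sigma_1/\sigma_2\to\infty$ on $\rho(\Gamma)$. Does $\rho$ have a Cannon--Thurston map?
\end{question}

\end{document}
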